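# Universality in the Deformation Theory of Dirac Structures and Lie Algebroids

Claude

*Autonomous unpublished manuscript*

## Abstract

We compare the formal and the smooth deformation theory of Poisson structures, Dirac structures and Lie algebroids. The first chapter turns actions of finitely presented groups into compactly supported Poisson structures. The second encodes infinite systems of polynomial inequalities by such actions. In the third we recover the inequalities from every nearby structure. The main result holds on every manifold of dimension at least seven. The formal deformations of a suitable structure project onto any prescribed algebraic germ defined over $\mathbb Z$, while its actual neighbours retract onto any prescribed effectively closed compact subset of that variety containing the base point. In particular, the space of Poisson structures is not locally connected, and a formal deformation of infinite order need not be tangent to any smooth deformation.

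## Introduction

The equations of motion of a mechanical system are determined by a Hamiltonian and by a geometric structure on phase space. Dirac structures, introduced by Courant [4], cover symplectic forms, Poisson brackets and constraints at once. To ask whether the kinematics of a system is stable is to ask which Dirac structures lie near a given one.

Since Gerstenhaber [6], such questions have been approached through formal power series. For Lie algebroids the formal theory is due to Crainic and Moerdijk [5]. For a Dirac structure $L$, Keller [12] and Keller and Waldmann [13], building on [14], showed that the obstruction to extending a deformation by one order lies in $H^3(L)$. The underlying $L_\infty$-algebra was later shown to be independent of choices [9]. The thesis [12] regards all this as a first step, to be followed by a passage from formal to smooth deformations, and leaves that passage open.

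In favourable cases the passage is possible. The Dirac structures in a quadratic Lie algebra form a real algebraic set. This set is locally contractible, and Artin's theorem [1] approximates formal deformations by convergent ones. Compact generalized complex manifolds have a Kuranishi theory [8], and Mărcuţ [15] described all Poisson structures near a Lie–Poisson sphere. On the negative side, formal equivalence of Poisson germs does not imply smooth equivalence [21]. The general local structure has remained unclear. To our knowledge it was not known whether the space of Poisson structures on a compact manifold is locally path connected, a question that goes back to Weinstein's survey [23].

The aim of this paper is to show that, from dimension seven on, there is no general passage from the formal to the smooth theory. Let $F$ be a system of integer polynomials on $\mathbb R^k$, and let $Z$ be a compact set with $0\in Z\subseteq F^{-1}(0)$. We assume only that some algorithm lists rational balls exhausting the complement of $Z$. We construct a Dirac structure $L$ and a map $r$ to $\mathbb R^k$, defined near $L$, with two properties.

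- The map $r$ sends the formal deformations of $L$ exactly onto the formal solutions of $F=0$.
- The map $r$ sends the Dirac structures in its domain exactly onto $Z$, and it has a continuous section over $Z$.

Thus $Z$ may be a point, a Cantor set or the Mandelbrot set while $F$ imposes no condition at all. The result holds in every exact Courant algebroid, and equally for Poisson structures and for Lie algebroids.

The closest earlier results are the universality theorems of Mnëv [17], Kapovich and Millson [11] and Vakil [19], which realize arbitrary *algebraic* singularities in moduli problems. Our encoding of polynomials by group relations follows their example. The new feature is that infinitely many inequalities can be imposed which formal deformations do not detect. We also use Vorobjev's coupling description of Poisson structures [20], the cut-off along a contact boundary of Cavalcanti and Mărcuţ [3], and the covering property of contractions familiar from blenders [2].

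The first chapter fixes the deformation problems and constructs Dirac structures from group actions. In the second chapter we translate the pair $(F,Z)$ into a recursion, then into functional equations, and finally into a finitely presented group. The third chapter studies the holonomy of nearby structures and ends with the main theorem and its consequences. The appendix treats effectively closed sets.

# 1 Dirac Structures and Flat Connections

Our examples are built from flat connections. This chapter explains how a flat connection gives a Dirac structure, and how much of the flatness survives when that structure is deformed.

## 1.1 Smooth and Formal Deformations

Throughout, $M$ is a manifold of dimension $n\geq7$, and $q=n-4$. The letter $\mathcal S$ denotes any one of the following spaces:

- **(P)** the Poisson structures on $M$;
- **(D)** the Dirac structures in a given exact Courant algebroid $E$ over $M$;
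- **(A)** the Lie algebroid structures on the trivial bundle $M\times\mathbb R^4$.

Dropping the integrability condition gives a larger space $\mathcal A$. It consists of bivector fields, of maximal isotropic subbundles, or of antisymmetric brackets with a Leibniz rule, respectively. We use the weak $C^\infty$-topology.

Fix a coordinate ball $\mathbb R^n\subseteq M$ which is relatively compact in a larger one. In case (D), $E$ is $TM\oplus T^*M$ with its bracket twisted by a closed three-form, and this form may be changed by any exact form [18]. We arrange that it vanishes on $\mathbb R^n$. Over $\mathbb R^n$, the graph of a bivector field is then integrable if and only if the field is Poisson. The graph of a Poisson structure with compact support in $\mathbb R^n$ is a Dirac structure in $E$.

**Definition 1.1.** Let $N\in\mathbb N\cup\{\infty\}$, where $0\in\mathbb N$.

1. Two smooth families with parameter $t$ are *congruent*, written $\equiv$, if their Taylor expansions at $t=0$ agree up to order $N$. A congruence class is a *family of order $N$*.
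2. A *smooth deformation* of $L\in\mathcal S$ is a smooth family $L_t$ in $\mathcal S$ with $L_0=L$.
3. A *formal deformation of order $N$* of $L$ is a family of order $N$ in $\mathcal A$ which starts at $L$ and is integrable up to congruence.

Writing $L_t$ as a graph over $L$ gives the definition in [12]. By Borel's lemma, families of order $\infty$ are the same as formal power series. Composition, inversion, flows, parallel transport and implicit functions all respect congruence. For $N=0$, congruence means equality at $t=0$.

## 1.2 Bivector Fields on a Product

A *connection* on a product $B\times D$ is a distribution complementary to the fibres $\{b\}\times D$. Let $\Pi$ be a bivector field whose $\bigwedge^2TB$-component is nondegenerate. Then $H=\Pi^\sharp(T^*B)$ is a connection, and $\Pi=\Pi_H+\Pi_V$ with $\Pi_H$ horizontal and $\Pi_V$ vertical. The next lemma is due to Vorobjev [20]. We include the proof because we need it up to congruence.

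**Lemma 1.2.** *Let $\Pi_t$ be a family of such bivector fields with $[\Pi_t,\Pi_t]\equiv0$.*

1. *For the horizontal lift $X$ of any vector field on $B$ we have $\mathcal L_X\Pi_V\equiv0$.*
2. *The curvature of $H$ is congruent to an expression which is pointwise linear in $\Pi_V$.*

*Proof.* The Hamiltonian vector fields $X_h$ with $h\in C^\infty(B)$ span $H$. Let $\alpha,\beta$ be one-forms annihilating $H$. Then $(\mathcal L_{X_h}\Pi_H)(\alpha,\beta)=0$, so $\mathcal L_{X_h}\Pi\equiv0$ gives $(\mathcal L_{X_h}\Pi_V)(\alpha,\beta)\equiv0$.

The expression $(\mathcal L_X\Pi_V)(\alpha,\beta)$ is function-linear in the horizontal field $X$, so it is congruent to zero for every such $X$. If $X$ is a horizontal lift, then $\mathcal L_X\Pi_V$ is vertical and hence determined by these values. This proves (1).

For (2), the vertical part of $[X_h,X_{h'}]\equiv X_{\{h,h'\}}$ is $\Pi_V^\sharp\,\mathrm d\{h,h'\}$. ∎

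## 1.3 A Base with Prescribed Fundamental Group

**Lemma 1.3.** *For every finite presentation of a group $\Gamma$ there is a compact parallelizable four-manifold $B$ with boundary such that:*

1. *$B$ is homotopy equivalent to the two-complex of the presentation.*
2. *$B$ carries a Poisson structure $\pi_B$ supported in its interior, and $\pi_B$ is nondegenerate on a compact domain $B_0$ which is a deformation retract of $B$.*
3. *$\operatorname{int}B\times\mathbb R^q$ is diffeomorphic to an open subset of $\mathbb R^n$.*

*Proof.* Attach to the four-ball a one-handle for each generator, and then two-handles along a Legendrian link representing the relators. This gives a symplectic manifold $B_0$ with convex contact boundary $(Y,\alpha)$ [22]. Its first Chern class is represented by the cochain of rotation numbers of the link [7, Proposition 2.3]. A stabilization changes a rotation number by $\pm1$, so we can make all of them zero. Since $B_0$ has the homotopy type of a two-complex, $TB_0$ is then trivial.

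Put $B=B_0\cup(Y\times[0,2])$. Extend the symplectic form over $Y\times[0,1)$ as $\mathrm d(g(s)\alpha)$. Here $g'>0$, with $g=e^s$ near $0$ and $g=e^{1/(1-s)}$ near $1$. The inverse of this form is $\Lambda_1/g'+\Lambda_2/g$, with bivector fields $\Lambda_1,\Lambda_2$ independent of $s$. It therefore extends smoothly by zero, which gives $\pi_B$.

By Hirsch's theorem [10], a parallelizable $n$-manifold without closed components immerses in $\mathbb R^n$. Apply this to the product of $B$ with a closed $q$-disc. Since $n>4$, a generic immersion is injective on the two-dimensional spine, and hence on a neighbourhood of the spine. That neighbourhood contains a copy of the whole product. ∎

We regard $\operatorname{int}B\times\mathbb R^q$ as an open subset of $\mathbb R^n\subseteq M$.

## 1.4 Suspension of Group Actions

Let $D_0\subset\mathbb R^q$ be a closed ball, and let $\mathcal G$ be the group of diffeomorphisms which are the identity outside $D_0$. Let $\Gamma$ act from the right on the universal cover $\tilde B$. Fix $\tilde b_0\in\tilde B$ over $b_0\in B_0$. Products of loops are read from right to left.

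**Lemma 1.4.** *Let $\rho_\circ\colon\Gamma\to\mathcal G$ be a homomorphism. Suppose there is a continuous map $\Psi_\circ\colon\tilde B\to\mathcal G$ with $\Psi_\circ(b\gamma)=\Psi_\circ(b)\rho_\circ(\gamma)$.*

*Then every homomorphism $\rho$ near $\rho_\circ$ is the holonomy of a flat connection $H_\rho$ on $B\times\mathbb R^q$. This connection is trivial outside $B\times D_0$ and depends continuously on $\rho$. If a family $\rho_t$ satisfies the relations of $\Gamma$ up to order $N$, the construction gives a family of order $N$ of flat connections with holonomy $\rho_t$.*

*Proof.* A convex combination of sufficiently $C^1$-close elements of $\mathcal G$ lies in $\mathcal G$. Using a fine partition of unity on $B$, we may therefore assume that $\Psi_\circ$ is smooth. Composing on the left with a fixed element, we may also assume $\Psi_\circ(\tilde b_0)=\mathrm{id}$.

Choose $\phi\geq0$ with compact support in $\tilde B$ such that $\sum_\gamma\phi(b\gamma^{-1})=1$ and $\phi(\tilde b_0)=1$. Put
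$$\Psi(b)=\sum_{\gamma\in\Gamma}\phi(b\gamma^{-1})\;\Psi_\circ(b\gamma^{-1})\circ\rho(\gamma).$$
Then $\Psi(b\gamma)=\Psi(b)\rho(\gamma)$ and $\Psi(\tilde b_0)=\mathrm{id}$. For $\rho=\rho_\circ$ we recover $\Psi_\circ$.

Only finitely many $\gamma$ contribute on $\operatorname{supp}\phi$. So for $\rho$ near $\rho_\circ$ the map $\Psi(b)$ is a diffeomorphism there, and by equivariance everywhere. The graphs $b\mapsto(b,\Psi(b)v)$ form a $\Gamma$-invariant foliation of $\tilde B\times\mathbb R^q$, which descends to $H_\rho$. The same formula applies to families of order $N$. ∎

Let $D$ be a closed ball containing $D_0$ in its interior. We now associate with $\rho$ an element $L_\rho\in\mathcal S$.

In cases (P) and (D), choose $\chi\in C_c^\infty(\mathbb R^q)$ equal to $1$ near $D$, and put
$$\pi_\rho=\chi\cdot\operatorname{hor}(\pi_B).$$
The horizontal lift of a flat connection preserves Schouten brackets, and $\mathrm d\chi$ annihilates $H_\rho$. Hence $\pi_\rho$ is Poisson. We extend it by zero to $M$ and let $L_\rho$ be $\pi_\rho$ or its graph.

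In case (A), $H_\rho$ is a Lie algebroid with some anchor $a$, and a frame of $TB$ trivializes it. Choose a compactly supported function $\chi'$ on $\operatorname{int}B\times\mathbb R^q$ equal to $1$ near $B_0\times D$. Take the anchor $\chi'a$ and the bracket
$$\chi'[e,e']+(a(e)\chi')\,e'-(a(e')\chi')\,e .$$
Where $\chi'\neq0$, multiplication by $\chi'$ identifies this structure with $H_\rho$. By continuity it is a Lie algebroid everywhere, and we extend it by zero.

In all three cases, a family $\rho_t$ as in Lemma 1.4 gives a formal deformation of order $N$.

Conversely, every element of $\mathcal A$ near $L_\rho$ *defines a connection* on $B_0\times D$. In cases (P) and (D) it is given there by a bivector field as in Section 1.2. In case (A) we take the image of the anchor. The connection defined by $L_\rho$ is $H_\rho$.

# 2 Encoding Inequalities by Group Actions

We now construct the group $\Gamma$. The difficulty is that infinitely many inequalities have to be expressed by finitely many relations.

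## 2.1 Universally Diophantine Sets

**Definition 2.1.** A set $Z\subseteq\mathbb R^k$ is *universally Diophantine* if there is a polynomial $Q\in\mathbb Z[\nu_1,\dots,\nu_m,z_1,\dots,z_k]$ such that $Q(\nu,0)>0$ for all $\nu\in\mathbb N^m$ and
$$Z=\{z\in\mathbb R^k\mid Q(\nu,z)\geq0\text{ for all }\nu\in\mathbb N^m\}.$$

**Examples 2.2.**

1. The polynomial $Q=1-\nu^2|z|^2$ gives $Z=\{0\}$.
2. For $k=1$, the polynomial $Q=(\nu z^2-1)((\nu+1)z^2-1)$ gives $Z=\{0\}\cup\{\pm j^{-1/2}\mid j\geq1\}$.
3. Every effectively closed set containing $0$ is universally Diophantine (Proposition A.1).

From now on we fix a compact universally Diophantine set $Z$, a polynomial $Q$ defining it, and a tuple $F$ of integer polynomials vanishing on $Z$. An *arc of order $N$* is a family $z_t$ of order $N$ in $\mathbb R^k$ with $z_0=0$ and $F(z_t)\equiv0$.

We enumerate $\mathbb N^m$, starting at $\nu^{(0)}=0$, by the following rule.

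- If $i<m$ is the first index with $\nu_i\neq0$, set $\nu_i$ to zero, increase $\nu_{i+1}$ by one, and put the old value of $\nu_i$ minus one in the first position.
- If $\nu_1=\dots=\nu_{m-1}=0$, pass to $(\nu_m+1,0,\dots,0)$.

This lists the tuples by increasing sum, and colexicographically within each sum. In particular $|\nu^{(j)}|\leq j$.

Put $\delta_i=1$ if $\nu_i=0$, and $\delta_i=0$ otherwise. The cases of the rule are selected by the products $\delta_1\cdots\delta_{i-1}(1-\delta_i)$ and $\delta_1\cdots\delta_{m-1}$. So the successor of $\nu$ is $S(\nu,\delta)$ for an integer polynomial map $S$.

Let $d=k+3m+1$, and write points of $\mathbb R^d$ as $s=(z,\nu,\delta,\mu,w)$. We impose the following equations on consecutive terms $s,s'$ of a sequence:
$$\begin{gathered}z'=z,\qquad \nu'=S(\nu,\delta),\qquad \delta_i\nu_i=0,\qquad \mu_i\nu_i=1-\delta_i,\\ Q(\nu,z)=w^2,\qquad F(z)=0.\end{gathered}\tag{2.1}$$

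**Lemma 2.3.**

1. *If a real sequence solves (2.1) and all $\delta_i$ are nonzero in its first term, then its $z$-component lies in $Z$.*
2. *For $z\in Z$ there is a solution $s^{(j)}(z)$ with $z$-component $z$ and with all $\delta_i=1$ for $j=0$. It is continuous in $z$ and has polynomial growth in $j$, uniformly on $Z$.*
3. *For an arc $z_t$ of order $N$ there is likewise a solution $s^{(j)}(z_t)$ up to congruence. It equals $s^{(j)}(0)$ at $t=0$, and each of its Taylor coefficients has polynomial growth in $j$.*

*Proof.* The third and fourth equations force $\delta_i$ to be the indicator of $\nu_i=0$. In (1), the sequence therefore starts at $\nu=0$ and runs through $\mathbb N^m$. The fifth equation then gives $z\in Z$.

For (2), take $\nu=\nu^{(j)}$ with its indicators $\delta_i$. Put $\mu_i=1/\nu_i$ if $\nu_i\neq0$ and $\mu_i=0$ otherwise, and put $w=\sqrt{Q(\nu^{(j)},z)}$.

For (3), use the same formulas. Since $Q(\nu^{(j)},0)\geq1$, the square root has a Taylor expansion, and its coefficients have polynomial growth. ∎

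Part (3) is the source of the gap between the two deformation theories: a formal arc satisfies all of the inequalities automatically.

## 2.2 Functional Equations

Let $p(x)=x/\sqrt{1+x^2}$, so that $p(x)^{-2}=x^{-2}+1$. Choose a smooth function $\beta$ supported in $(-\frac1{25},\frac1{25})$ with $\beta(0)=1$. For a sequence $c=(c^{(j)})$ of polynomial growth put
$$\Sigma c\,(x)=\sum_{j\geq0}2^{-j}c^{(j)}\,\beta(x^{-2}-j-1)\quad(x>0),\qquad \Sigma c\,(x)=0\quad(x\leq0).$$
The summands have disjoint supports, and their $C^l$-norms decay exponentially for every $l$. Hence $\Sigma c$ is smooth, and $\Sigma c\,(1)=c^{(0)}$. If $c'$ denotes the shifted sequence $(c^{(j+1)})$, then
$$2\,(\Sigma c)\circ p=\Sigma c'\quad\text{on }(-5,5).\tag{2.2}$$

Introduce variables $f=(f_0,f_1,\dots,f_d)$ and $f'=(f'_0,\dots,f'_d)$. We write $f_z$ and $f_\delta$ for the components corresponding to $z$ and $\delta$.

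Let $h\geq1$ bound the degrees in (2.1). Let $\mathcal F$ consist of $2f_0'-f_0$ together with the polynomials
$$f_0^{\,h}\;G\Big(\frac{f_1}{f_0},\dots,\frac{f_d}{f_0};\ \frac{2f'_1}{f_0},\dots,\frac{2f'_d}{f_0}\Big),$$
one for each equation $G(s;s')=0$ in (2.1). All elements of $\mathcal F$ are integer polynomials without constant term.

**Lemma 2.4.**

1. *For $\varepsilon>0$ and $z\in Z$, the map $f^z=\varepsilon\,(\Sigma1,\Sigma s(z))$ satisfies $R(f^z,f^z\circ p)=0$ on $(-5,5)$ for all $R\in\mathcal F$. It depends continuously on $z$ in the $C^\infty$-topology. For an arc of order $N$ the same equations hold up to congruence.*
2. *Let $X$ be a set, and let $\bar P\colon X\to X$ and $\varphi\colon X\to\mathbb R^{d+1}$ satisfy $R(\varphi,\varphi\circ\bar P)=0$ for all $R\in\mathcal F$. If $\varphi_0$ and all components of $\varphi_\delta$ are nonzero at $x$, then $\varphi_z(x)/\varphi_0(x)\in Z$.*

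*Proof.* By (2.2) we have $2f_0\circ p=f_0$. On the support of the $j$-th summand, the polynomial belonging to $G$ takes the value $(\varepsilon2^{-j}\beta)^h\,G(s^{(j)};s^{(j+1)})$, which is zero. Elsewhere all of its arguments vanish. Continuity follows from the exponential decay.

In (2) we have $\varphi_0(\bar P^jx)=2^{-j}\varphi_0(x)\neq0$. The values of $(\varphi_1,\dots,\varphi_d)/\varphi_0$ at the points $\bar P^jx$ therefore solve (2.1), and Lemma 2.3 applies. ∎

## 2.3 The Group

Write points of $\mathbb R^q=\mathbb R^{q-2}\times\mathbb R^2$ as $v=(x,y)$. Put
$$K=[-2,2]^q,\qquad K'=[-4,4]^q,\qquad\Omega=(-5,5)^q .$$

We use generators $P,J,U$, generators $A_i$ for $i\in\{*,0,\dots,d\}$, and generators $W_\sigma$ for $\sigma\in\{\pm1\}^q$. Write $[a,b]=aba^{-1}b^{-1}$ and $A_i'=P^{-1}A_iP$.

For a monomial $\mathfrak m$ of degree $l\geq1$ in $f,f'$, put
$$U_{\mathfrak m}=[G_1,[G_2,\dots,[G_l,U]\dots]],$$
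where each factor $f_i$ of $\mathfrak m$ contributes a letter $A_i$, and each factor $f_i'$ contributes $A_i'$. For $R=\sum c_{\mathfrak m}\mathfrak m$ put $U_R=\prod U_{\mathfrak m}^{c_{\mathfrak m}}$, in any fixed order. Let $\mathcal R$ be the following finite list of words:

- **(a)** $J^4$, $(UJ)^6$, $(A_iJ)^4$;
- **(b)** $[J^2,U]$, $[J^2,A_i]$, $[P^{-1},J^2]$, $[P^{-1},U]$;
- **(c)** $A_*UA_*^{-1}U^{-2}$, $[A_iUA_i^{-1},U]$;
- **(d)** $U_R$ for $R\in\mathcal F$.

**Definition 2.5.** $\Gamma$ is the group with these generators and with the relations
$$gW_\sigma=W_\sigma g\qquad(g\in\mathcal R,\ \sigma\in\{\pm1\}^q).$$

The words in $\mathcal R$ are not themselves relators. They will act trivially on $\Omega$, but they need not do so outside it.

Let $f_0,\dots,f_d$ be smooth functions with $|f_i|\leq\frac12$, and put $f_*=1$. Let $P$ act by applying $p$ to each coordinate of $x$ and fixing $y$. Let $J,U,A_i$ fix $x$ and act on $y$ by the matrices
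$$\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}(1+f_i(x_1))^{1/2}&0\\0&(1+f_i(x_1))^{-1/2}\end{pmatrix}.$$
These are time-one maps of vector fields: $-\frac12\sum x_l^3\partial_{x_l}$ for $P$, and the logarithms of the matrices for the others. Multiply these fields by a fixed cut-off function. We take it equal to $1$ on so large a set that, at points of $\Omega$, the words in $\mathcal R$ are still computed by the formulas above.

Let $W_\sigma$ be the time-one map of a vector field supported in $\Omega$ which equals $-\log(\frac32)(v-3\sigma)$ on $K'$. Then
$$W_\sigma(v)=\tfrac23v+\sigma\quad\text{on }K'.$$
Let $D_0$ be a ball containing $\Omega$ and all of these supports. We denote the resulting assignment of elements of $\mathcal G$ to the generators by $\rho_f$.

**Lemma 2.6.** *If $R(f,f\circ p)=0$ on $(-5,5)$ for all $R\in\mathcal F$, then $\rho_f$ defines a homomorphism $\Gamma\to\mathcal G$. The same holds up to congruence. The homomorphism $\rho_\circ$ obtained from $f=0$ satisfies the hypothesis of Lemma 1.4.*

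*Proof.* The matrices of $J$ and $A_iJ$ have trace $0$, and that of $UJ$ has trace $1$. All have determinant $1$, so their orders are $4$, $4$ and $6$. Moreover $J^2$ acts as $y\mapsto-y$.

Conjugation by $A_i$ multiplies the upper entry of a unipotent upper triangular matrix by $1+f_i$. Conjugation by $A'_i$ multiplies it by $1+f_i\circ p$. Hence $U_R$ acts by the unipotent matrix with upper entry $R(f,f\circ p)$.

It follows that every $g\in\mathcal R$ acts as the identity on $\Omega$. Therefore $g$ commutes with the whole flow $W_{\sigma,\tau}$, which has compact support in $\Omega$. If $g\equiv\mathrm{id}$ on $\Omega$, the commutation holds up to congruence.

It remains to construct $\Psi_\circ$. By Lemma 1.3 it suffices to do so on the universal cover of the presentation complex. On the edges issuing from the base point we use the flows of the generators, and we extend equivariantly. This gives, for each word $g$, a path $g_s$ from $\mathrm{id}$ to $\rho_\circ(g)$.

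The two-cell of the relation $gW_\sigma=W_\sigma g$ is a square, and on it we put $\Psi_\circ(s,\tau)=g_sW_{\sigma,\tau}$. This has the required boundary values because $g_1W_{\sigma,\tau}=W_{\sigma,\tau}g_1$. ∎

# 3 Deformation of the Encoded Structures

Let $H_\circ$ be the connection belonging to $\rho_\circ$. A structure near $L_{\rho_\circ}$ need not be of the form $L_\rho$. Its rank may be larger, and its holonomy need not preserve the splitting of the fibre into $x$ and $y$. We show that it nevertheless solves the functional equations.

## 3.1 The Holonomy of Nearby Structures

Represent the generators of $\Gamma$ by loops in $B_0$ based at $b_0$. For each relation choose a homotopy in $B_0$ between its two sides. For a connection on $B_0\times D$ and a word $g$, let $\hat g$ be the parallel transport along the corresponding loop.

We work in a $C^1$-neighbourhood $\mathcal V$ of $H_\circ$. Only finitely many words and homotopies occur below. We take $\mathcal V$ so small that the lifts of all paths involved, starting in $D_0$, stay in $B_0\times D$. We also require that the maps $\hat g$ are as $C^1$-close to $\rho_\circ(g)$ as the finitely many estimates below demand.

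In Sections 3.1 and 3.2, $N$ is finite. We consider a smooth family $L_t$ in $\mathcal A$ which is integrable up to order $N$ and defines connections in $\mathcal V$. A single element of $\mathcal S$ is the case $N=0$.

**Lemma 3.1.** *For every $g\in\mathcal R$ we have $\hat g\equiv\mathrm{id}$ on $K$.*

*Proof.* For $v\in K$, choose $\sigma$ with $|v_l-\sigma_l|\leq1$ for all $l$. Then $W_\sigma^{-1}(v)\in[-\frac32,\frac32]^q$. For small $\mathcal V$ we therefore have
$$K\subseteq\bigcup_\sigma\hat W_\sigma(K),\qquad\|\mathrm d\hat W_\sigma\|\leq\tfrac34\ \text{ on }K',\qquad\hat g(K)\subseteq K'.\tag{3.1}$$

We claim that the curvature is $O(t^{N+1})$ along the lifts, starting in $\{b_0\}\times K$, of all paths in the chosen homotopies. In case (A) this is clear, since the anchor preserves brackets up to congruence.

In cases (P) and (D), Lemma 1.2 shows that parallel transport preserves $\Pi_V$ up to $O(t^{N+1})$. By (3.1), on the fibre over $b_0$,
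$$\sup_K|\Pi_V|\leq\tfrac9{16}\sup_K|\Pi_V|+O(t^{N+1}).$$
So $\Pi_V=O(t^{N+1})$ on $K$, and hence along the lifts. The second part of Lemma 1.2 now proves the claim.

The variation of the endpoint of a lift under a homotopy is an integral of the transported curvature. Hence $\hat g\hat W_\sigma-\hat W_\sigma\hat g=O(t^{N+1})$ on $K$.

Write a point $v\in K$ as $\hat W_\sigma(v')$ with $v'\in K$. Since $K'$ is convex,
$$|\hat g(v)-v|\leq|\hat W_\sigma(\hat g(v'))-\hat W_\sigma(v')|+O(t^{N+1})\leq\tfrac34|\hat g(v')-v'|+O(t^{N+1}).$$
Taking the supremum over $K$ gives $\hat g-\mathrm{id}=O(t^{N+1})$ on $K$. ∎

These congruences say that certain Taylor coefficients in $t$ vanish on $K$. They may therefore be differentiated with respect to $v$.

## 3.2 Recovering the Functional Equations

The following definitions make sense for every connection in $\mathcal V$.

The map $\varsigma=\hat J^2$ is $C^1$-close on $K'$ to $\varsigma_0(x,y)=(x,-y)$. So for each $x\in[-2,2]^{q-2}$ there is a unique $y=\eta(x)\in[-2,2]^2$ for which the $y$-component of $\varsigma(x,y)$ equals $y$. The function $\eta$ is smooth and $C^1$-small. Put $v(x)=(x,\eta(x))$.

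For a word $G$, let $\bar G(x)$ be the $x$-component of $\hat G(v(x))$. Let $X=(-\frac32,\frac32)^{q-2}$. Since $|p|<1$, we have $\bar P(X)\subseteq X$.

Write $\langle a\rangle$ for the entry of a matrix $a$ in row $y_1$ and column $y_2$. Define
$$\varphi_i(x)=\frac{\big\langle\mathrm d\widehat{[A_i,U]}\,(v(x))\big\rangle}{\big\langle\mathrm d\hat U(v(x))\big\rangle}.\tag{3.2}$$
The denominator is close to $1$. If the holonomy is $\rho_f$, then $\eta=0$ and $\varphi_i(x)=f_i(x_1)$.

**Proposition 3.2.** *For every $R\in\mathcal F$ we have $R(\varphi,\varphi\circ\bar P)\equiv0$ on $X$.*

*Proof.* By Lemma 3.1, the words (a)–(d) may be used as relations near the points $v(x)$ with $x\in(-\frac74,\frac74)^{q-2}$. All base points occurring below are of this form, up to congruence.

*Step 1: the fixed set of $\varsigma$.* The map $\Phi=\frac12(\mathrm{id}+\varsigma_0\varsigma)$ is $C^1$-close to the identity. From $\varsigma^2\equiv\mathrm{id}$ we get $\Phi\varsigma\equiv\varsigma_0\Phi$. By the definition of $\eta$, the $y$-component of $\Phi(v(x))$ is zero. Hence $\Phi(\varsigma v(x))\equiv\Phi(v(x))$, and so $\varsigma v(x)\equiv v(x)$.

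Conversely, by uniqueness of $\eta$, a point fixed by $\varsigma$ up to congruence lies on the graph of $\eta$ up to congruence. By (b), the maps $\hat P,\hat J,\hat U,\hat A_i$ commute with $\varsigma$. For each of them we conclude that
$$\hat G(v(x))\equiv v(\bar G(x)).$$

*Step 2: $\hat J$, $\hat U$ and $\hat A_i$ fix this set pointwise.* Let $G$ be one of the words $J$, $UJ$, $A_iJ$, and let $l\leq6$ be its exponent in (a). Then $\bar G^l\equiv\mathrm{id}$ on $X$.

The map $b=\bar G-\mathrm{id}$ is $C^1$-small, and we may assume that its Lipschitz constant is at most $\frac1{20}$. For $j<l$ we then have
$$|b(\bar G^jx)-b(x)|\leq\big((\tfrac{21}{20})^j-1\big)|b(x)|\leq\tfrac12|b(x)| .$$
Since $\bar G^lx-x=\sum_{j<l}b(\bar G^jx)$, it follows that $|\bar G^lx-x|\geq\frac l2|b(x)|$. Hence $b\equiv0$ on $X$. So $\hat J$, $\hat U$ and $\hat A_i$ fix $v(x)$ for $x\in X$, up to congruence.

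*Step 3: linear algebra at a fixed point.* Fix $x\in X$, and regard derivatives at $v(x)$ as matrices over the local ring $\Lambda=\mathbb R[t]/(t^{N+1})$. The involution $\mathrm d\varsigma$ splits $\Lambda^q$ into free eigenmodules $T^+$ and $T^-$, of ranks $q-2$ and $2$. By Step 1, $T^+$ is spanned by the tangent vectors of the graph of $\eta$.

The matrices $u=\mathrm d\hat U$ and $a_i=\mathrm d\hat A_i$ preserve this splitting. By Step 2 they are the identity on $T^+$.

By (c), $u$ is conjugate to $u^2$ on $T^-$. Its determinant there is therefore $1$, and its trace $\tau$ satisfies $\tau=\tau^2-2$. At $t=0$ the trace is close to $2$, so $\tau+1$ is a unit and $\tau=2$. Thus $u=1+\mathsf n$, where $\mathsf n^2=0$ and $\operatorname{tr}\mathsf n=0$.

Since $\langle\mathsf n\rangle$ is a unit, $\mathsf n$ has a cyclic vector in $T^-$. Its centralizer there is thus $\Lambda+\Lambda\mathsf n$. By (c), the traceless matrix $a_i\mathsf na_i^{-1}$ lies in this centralizer. Hence
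$$a_i\mathsf na_i^{-1}=(1+c_i)\,\mathsf n$$
for some $c_i\in\Lambda$. For every $c\in\Lambda$ we obtain
$$[a_i,1+c\,\mathsf n]=1+c_ic\,\mathsf n.\tag{3.3}$$
Taking $c=1$ and comparing with (3.2) gives $c_i=\varphi_i(x)$.

*Step 4: the equations.* Since $\hat P$ commutes with $\hat U$, the derivative $\mathrm d\hat P$ conjugates the matrix $\mathsf n$ at $x$ to the matrix $\mathsf n$ at $\bar P(x)$. Therefore $\mathrm d\hat A_i'$ satisfies (3.3) with $\varphi_i(\bar P(x))$ in place of $c_i$.

By induction on the degree of the monomials, and using $\mathsf n^2=0$,
$$\mathrm d\hat U_R=1+R\big(\varphi(x),\varphi(\bar P(x))\big)\,\mathsf n .$$
The left side is $1$ by (d), and $\langle\mathsf n\rangle$ is a unit. ∎

## 3.3 Universality

We can now prove the main result.

**Theorem 3.3.** *Let $M$ be a manifold of dimension at least seven. Let $\mathcal S$ be the space of Poisson structures on $M$, of Dirac structures in an exact Courant algebroid over $M$, or of Lie algebroid structures on $M\times\mathbb R^4$. Let $Z\subset\mathbb R^k$ be a compact universally Diophantine set, for instance any compact effectively closed set containing $0$. Let $F$ be a tuple of integer polynomials vanishing on $Z$.*

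*Then there are an element $L\in\mathcal S$, an open neighbourhood $\mathcal O\subseteq\mathcal A$ of $L$, and a continuous map $r\colon\mathcal O\to\mathbb R^k$ with $r(L)=0$. The map $r$ takes smooth families to smooth functions, respects congruence, and has the following properties.*

1. *We have $r(\mathcal O\cap\mathcal S)=Z$. There is a continuous map $\iota\colon Z\to\mathcal O\cap\mathcal S$ with $\iota(0)=L$ and $r\circ\iota=\mathrm{id}$.*
2. *Let $N\in\mathbb N\cup\{\infty\}$. A series $z_t$ with $z_0=0$ is congruent to $r(L_t)$ for some formal deformation $L_t$ of $L$ of order $N$ if and only if $F(z_t)\equiv0$.*

*Proof.* As $\varepsilon\to0$, the maps $f^z$ of Lemma 2.4 tend to zero in the $C^\infty$-topology, uniformly for $z\in Z$. Fix $\varepsilon$ so small that Lemmas 2.6 and 1.4 apply to every $\rho_{f^z}$ and give connections in $\mathcal V$. Put
$$\iota(z)=L_{\rho_{f^z}},\qquad L=\iota(0).$$
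The map $\iota$ is continuous.

Let $x_*=(1,0,\dots,0)\in X$. Let $\mathcal O$ consist of those elements of $\mathcal A$ which define a connection in $\mathcal V$ for which $\varphi_0(x_*)$ and all components of $\varphi_\delta(x_*)$ are nonzero. This set is open. On it we define
$$r=\frac{\varphi_z(x_*)}{\varphi_0(x_*)} .$$
The map $r$ is built from parallel transport and an implicit function, so it has the stated regularity.

At $\iota(z)$ we have $\varphi(x_*)=f^z(1)=\varepsilon\,(1,s^{(0)}(z))$. Hence $\iota(z)\in\mathcal O$ and $r(\iota(z))=z$. For an arbitrary element of $\mathcal O\cap\mathcal S$, Proposition 3.2 with $N=0$ and Lemma 2.4 show that the value of $r$ lies in $Z$. This proves (1).

Let $z_t$ be an arc of order $N$. Lemmas 2.4, 2.6 and 1.4 give a formal deformation $L_t$ of $L$ of order $N$ with holonomy $\rho_{f^{z_t}}$. The computation just made gives $r(L_t)\equiv z_t$.

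Conversely, let $L_t$ be any formal deformation of $L$ of order $N$. The components of $f_0^{\,h}F(f_z/f_0)$ belong to $\mathcal F$, and $\varphi_0(x_*)\neq0$. Proposition 3.2 therefore gives $F(r(L_t))\equiv0$. For $N=\infty$ we apply this to every finite order. ∎

**Corollary 3.4.** *Each of the spaces $\mathcal S$ in Theorem 3.3 has the following properties.*

1. *It is not locally connected, and so not locally path connected.*
2. *Every nonempty compact effectively closed set is homeomorphic to a retract of an open subset of $\mathcal S$.*
3. *Some $L\in\mathcal S$ has a formal deformation of infinite order whose first-order term is tangent to no smooth deformation of $L$.*
4. *For every $h\geq2$, some $L\in\mathcal S$ has a first-order deformation which extends to order $h-1$ but not to order $h$.*

*Proof.* For (1), take $Z$ from Example 2.2(2) and $F=0$. The map $r$ is constant on every connected subset of $\mathcal O\cap\mathcal S$. But every neighbourhood of $L$ contains $\iota(j^{-1/2})$ for large $j$.

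For (2), move the set away from the origin by a rational translation, and add $0$ as an isolated point. Apply the theorem and remove $r^{-1}(0)$ from $\mathcal O$.

For (3), take $k=1$, $Z=\{0\}$ and $F=0$. There is a formal deformation of infinite order with $r(L_t)\equiv t$. On the other hand, $r$ vanishes along every smooth deformation for small $t$.

For (4), take $k=1$, $Z=\{0\}$ and $F=z^h$. The arc $z_t=t$ has order $h-1$. No series $t+O(t^2)$ satisfies $z_t^h=O(t^{h+1})$. ∎

**Remarks 3.5.**

1. In cases (P) and (D), part (3) of the corollary is a statement about a class in $H^2(L)$. Indeed, $\mathrm dr$ depends only on the restriction to $B_0\times D$. There every coboundary is tangent to a smooth deformation by a compactly supported flow, so $\mathrm dr$ vanishes on coboundaries. We thus obtain a class for which all obstructions of [12] vanish along a suitable sequence of extensions, but which is not the class of any smooth deformation.

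2. The set $\mathcal O$ is open already in the $C^1$-topology, and the structures $\iota(z)$ agree outside a fixed compact set. So the results hold in every $C^l$-topology with $l\geq1$, weak or strong.

3. The theorem describes a retract of the space of structures, not the whole local moduli space. We also do not know the smallest possible dimension. On surfaces every bivector field is Poisson, and our argument says nothing about dimensions three to six.

# Appendix A: Effectively Closed Sets

A set $Z\subseteq\mathbb R^k$ is *effectively closed* if its complement is the union of a recursively enumerable family of open balls with rational centres and radii. Examples are the middle-third Cantor set, the Menger sponge, the Hawaiian earring and the Mandelbrot set.

We use the theorem of Davis, Putnam, Robinson and Matiyasevich [16]: every recursively enumerable subset of $\mathbb N^l$ has the form
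$$\{a\mid\Delta(a,a')=0\text{ for some }a'\in\mathbb N^{l'}\}$$
for an integer polynomial $\Delta$.

**Proposition A.1.** *Every effectively closed set $Z$ containing $0$ is universally Diophantine.*

*Proof.* Replace each listed ball by all concentric balls of smaller rational radius. The closure of every listed ball then misses $Z$.

Encode the ball $\{z\mid|(b+1)z-a^++a^-|<c\}$ by the tuple $(a^+,a^-,b,c)\in\mathbb N^{2k+2}$. Let $\Delta$ be a polynomial for the set of codes of the listed balls, and put
$$Q=|(b+1)z-a^++a^-|^2-c^2+(c^2+1)\Delta^2 .$$
Here $\nu$ consists of the code and the auxiliary variables of $\Delta$.

If $\Delta(\nu)\neq0$, then $Q\geq1$ for all $z$. If $\Delta(\nu)=0$, then $Q\geq0$ says that $z$ lies outside the corresponding listed ball. In that case $Q(\nu,0)>0$, because $0$ lies outside the closure of the ball. ∎
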